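\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb, amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\PN{\mathcal{P}(\mathbb{N})}
\def\W{\mathcal{W}}
\def\V{\mathcal{V}}
\def\eps{\varepsilon}

\title{Lattices of Pervasive Subalgebras\\ and a Question of Gelfand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A uniform algebra $A$ on $X$ is {\em pervasive} if its restriction to
each proper closed subset $F$ of $X$ is dense in $C(F)$. Gorkin and
O'Farrell found an infinite descending chain of pervasive subalgebras
in every proper pervasive algebra that has a nonconstant unimodular
element. We prove four things. (1) Under their hypotheses, the whole
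lattice of subsets of $\N$ imbeds among the pervasive subalgebras of
$A$. (2) If $X$ is perfect and metrizable, the same holds for
{\em every} pervasive algebra on $X$, including $C(X)$. (3) For
arbitrary $X$, a descending chain exists as soon as $A$ has a character
outside $X$. (4) There need not be such a character: some proper
pervasive algebra has maximal ideal space $[0,1]$.

The last result settles a problem of Gorkin and O'Farrell. It also
gives a negative answer to Gelfand's question whether $C([0,1])$ is the
only uniform algebra with maximal ideal space $[0,1]$.
\end{abstract}

\section{Introduction}

Our subject is the family of pervasive subalgebras of a given uniform
algebra. We ask how large it is, and whether its size depends on a
supply of unimodular functions or of characters.

Let $X$ be a compact Hausdorff space. A {\em uniform algebra on $X$}
is a closed, unital, point-separating subalgebra $A$ of $C(X)$. It is
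{\em proper} if $A\ne C(X)$. We write $M(A)$ for its space of
characters, and regard $X$ as a subset of $M(A)$. Our reference for
the general theory is \cite{Ga}.

\medskip
Two notions are central.

\medskip
Following Hoffman and Singer \cite{HS}, we call $A$ {\em pervasive on
$X$} if $A|F$ is dense in $C(F)$ for each nonempty closed set
$F\ne X$. The algebra $C(X)$ itself counts as pervasive.

\medskip
We say that $A$ {\em contains a pervasive copy of $\PN$} if there are
distinct subalgebras $A_S\subseteq A$, one for each $S\subseteq\N$,
all proper and pervasive on $X$, such that
$$A_S\cap A_T=A_{S\cap T},\qquad
\textup{clos}(A_S+A_T)=A_{S\cup T}.$$
Thus both lattice operations are preserved, and $A_S\subseteq A_T$
exactly when $S\subseteq T$.

\medskip
The disk algebra is pervasive on the circle, and so is its subalgebra
defined by $f(0)=f(1)$; see de Paepe and Wiegerinck \cite{PW}.
Gorkin and O'Farrell developed this device of identifying characters.
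They proved that a proper pervasive algebra containing a nonconstant
unimodular function has an infinite descending chain of pervasive
subalgebras \cite[\S3.2]{GO}. The members of their chain have finite
codimension, and its intersection need not be pervasive. They also
produced one particular space, the common boundary of infinitely many
lakes of Wada, that carries a family of pervasive Dirichlet algebras
ordered like $\PN$ \cite[\S3.3]{GO}. We know of no later improvement
of either result.

Our main result, Theorem~\ref{T:main}, shows that the order structure
seen in that example is the rule. Every algebra covered by the chain
theorem contains a pervasive copy of $\PN$. If $X$ is perfect and
metrizable, then every pervasive algebra on $X$ contains one, with no
further hypothesis. In the metrizable case this determines exactly
which ordered sets occur among the pervasive subalgebras. It also shows
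that a compact metrizable space carries a proper pervasive algebra if
and only if it is perfect. (Feinstein and Izzo \cite{FI} have
constructed essential algebras on all these spaces. Theirs are regular
on the space, and so are not pervasive.)

Identifying characters is possible only if $M(A)\ne X$. We show in
Proposition~\ref{P:chain} that this condition alone yields a descending
chain, on any $X$. One might hope that every proper pervasive algebra
satisfies it. Gorkin and O'Farrell asked for a proof of this when
$X=[0,1]$ \cite[\S6, Question 6]{GO}. Their problem is a special case
of Gelfand's question \cite{Ge} whether $M(A)=[0,1]$ forces
$A=C([0,1])$. Wilken \cite{Wi} and Feinstein and Somerset \cite{FS}
obtained affirmative answers under hypotheses of strong regularity, and
the general question is still recorded as open in \cite{FI}.

In Theorem~\ref{T:arc} we construct a proper pervasive algebra with
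$M(A)=X=[0,1]$. So the metrizable case of the main theorem includes
algebras in which no characters can be identified. The example answers
Gelfand's question in the negative. It does the same for a question
from the 1965 Tulane symposium, discussed by Anderson and Izzo
\cite{AI}: must $A$ equal $C(M(A))$ if every continuous function on
$M(A)$ is locally a uniform limit of elements of $A$?

One case of the chain problem is left undecided here, namely that in
which $X$ is not metrizable and $M(A)=X$.

Section~\ref{background} collects background and two lemmas.
Section~\ref{lattices} contains the main theorem and its consequences.
Section~\ref{arc}, which can be read independently, gives the example
on the interval. A few questions come last.

\section{Preliminaries}\label{background}

\subsection{Notation and Definitions}
We write $\N=\{1,2,\dots\}$, $\D$ for the open unit disk, and
$\|f\|_F=\sup_F|f|$. A space is {\em perfect} if it is nonempty and has
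no isolated points. Measures are regular complex Borel measures, and
$A^\perp$ is the space of measures on $X$ that annihilate $A$. A
function is {\em unimodular} if it has modulus $1$ everywhere on $X$.

A {\em point derivation} at $\phi\in M(A)$ is a linear functional $D$
with $D(fg)=\phi(f)Dg+\phi(g)Df$. A point $x\in X$ is a {\em peak
point} if some $p\in A$ has $p(x)=1$ and $|p|<1$ on
$X\setminus\{x\}$.

\subsection{Known Results}
By duality, a closed unital subalgebra of $C(X)$ is dense on every
proper closed subset if and only if each of its nonzero annihilating
measures has support $X$ (cf.\ \v{C}erych \cite{Ce}). If $X$ is
perfect, such a subalgebra automatically separates points, and so is
pervasive. A closed subalgebra of $C(X)$ that contains a pervasive
algebra is pervasive. We also use the following.

\begin{prop}[see \cite{HS} and {\cite[\S\S1--2]{GO}}]\label{P:known}
If $A$ is proper and pervasive on $X$, then every real-valued element
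of $A$ is constant, $M(A)$ is connected, $X$ is perfect, and $X$ is the
Shilov boundary of $A$.
\end{prop}

On a metrizable space the peak points are dense in the Shilov boundary
\cite[\S II.11]{Ga}. So if $A$ is pervasive on a perfect metrizable
$X$, each nonempty open subset of $X$ contains infinitely many peak
points.

\begin{prop}[{\cite[pp.~222--3]{HS}}, \cite{NOS}; see
{\cite[\S4.2]{GO}}]\label{P:cantor}
Let $K\subset\C$ be a Cantor set whose nonempty relatively open subsets
all have positive area, and let $\Omega=\hat\C\setminus K$. Let
$A(\Omega)$ be the algebra of functions continuous on $\hat\C$ and
holomorphic on $\Omega$. Then $A(\Omega)$ restricts isometrically to a
pervasive algebra on $K$.
\end{prop}

\subsection{Two Lemmas}

\begin{lem}\label{L:local}
Let $A$ be pervasive on $X$, let $F\ne X$ be a nonempty closed set, and
let $D$ be a point derivation at $\phi\in M(A)$. If
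$|Df|\le C\|f\|_F$ for all $f\in\ker\phi$, then $D=0$.
\end{lem}

\begin{proof}
Otherwise, since $D1=0$, there is $w\in\ker\phi$ with $Dw=1$. For
$f\in A$ we have $\phi(f)=D(fw)$, so $|\phi(f)|\le C\|w\|\|f\|_F$.
Hence $Df=D(f-\phi(f))$ is also bounded by a multiple of $\|f\|_F$.
By density, $\phi$ and $D$ extend to a character of $C(F)$ and a
nonzero point derivation at that character. This is impossible, since
each element of a maximal ideal of $C(F)$ is a product of two elements
of that ideal.
\end{proof}

The second lemma is a standard kind of peak interpolation.

\begin{lem}\label{L:peak}
Let $x_1,\dots,x_n$ be distinct peak points for a uniform algebra $A$
on $X$. Let $c_1,\dots,c_n\in\D$, and let $g\in C(X)$ with $\|g\|<1$.
Then some $u\in g+A$ has $\|u\|<1$ and $u(x_i)=c_i$ for all $i$.
\end{lem}

\begin{proof}
Choose $u_0\in g+A$ with $u_0(x_i)=c_i$, and let $J$ be the ideal of
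elements of $A$ that vanish at every $x_i$. A measure $\sigma\perp J$
has the form $\mu+\sum b_i\delta_{x_i}$ with $\mu\in A^\perp$.
Integrating powers of peaking functions shows that $\mu(\{x_i\})=0$,
so $\|\sigma\|=\|\mu\|+\sum|b_i|$. With
$r=\max\{\|g\|,|c_1|,\dots,|c_n|\}$ we get
$$\Big|\int u_0\,d\sigma\Big|
=\Big|\int g\,d\mu+\sum b_ic_i\Big|\le r\|\sigma\|.$$
By the Hahn--Banach theorem, $\textup{dist}(u_0,J)\le r<1$. So $u$ may
be found in $u_0+J$.
\end{proof}

\section{Lattices and Pervasiveness}\label{lattices}

\subsection{Descending Chains}
We start with the method of identifying characters, as in
\cite{PW,GO}. Arguing with measures removes the need for a unimodular
function.

\begin{prop}\label{P:chain}
If $A$ is pervasive on $X$ and $M(A)\ne X$, then $A$ contains an
infinite strictly descending chain of algebras pervasive on $X$.
\end{prop}

\begin{proof}
The algebra $A$ is proper, so $X$ is perfect and $M(A)$ is connected.
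Hence the nonempty open set $M(A)\setminus X$ is infinite. Take
distinct points $\phi_0,\phi_1,\dots$ in it, and put
$$A_n=\{f\in A:\phi_0(f)=\phi_1(f)=\dots=\phi_n(f)\}.$$
These closed unital algebras decrease strictly, because $A$
interpolates arbitrary values on finite subsets of $M(A)$.

Let $\mu\perp A_n$ be supported on a closed set $F\ne X$. As a
functional on $A$, it equals some combination $\sum_{k\le n}a_k\phi_k$.
Fix $j\le n$ and take $g\in A$ with $\phi_k(g)=\delta_{jk}$ for
$k\le n$. Then $a_j\phi_j(f)=\int fg\,d\mu$ for $f\in A$. If
$a_j\ne0$, then $\phi_j$ extends to a character of $C(F)$, and so lies
in $X$, which is false. Thus $\mu\perp A$, and $\mu=0$.
\end{proof}

The rest of the section is devoted to a much stronger conclusion.

\begin{thm}\label{T:main}
Let $A$ be pervasive on $X$. Suppose that either
\begin{enumerate}
\item[(a)] $X$ is perfect and metrizable, or
\item[(b)] $A$ is proper and contains a nonconstant unimodular
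function.
\end{enumerate}
Then $A$ contains a pervasive copy of $\PN$.
\end{thm}

By Proposition~\ref{P:known}, part (a) covers every proper pervasive
algebra on a metrizable space. We first build the lattice from point
derivations, when there are enough of them. This leads to (b), and to
one instance of (a) on a Cantor set. We then transplant that instance
into an arbitrary $A$.

\subsection{Lattices from Point Derivations}

\begin{lem}\label{L:der}
Let $B$ be pervasive on a perfect space $X$, and let $p\in B$ be
nonconstant, with $\|p\|\le1$. Suppose there are nonzero bounded point
derivations $D_k$ at characters $\phi_k$ ($k\in\N$) such that the
numbers $\lambda_k=\phi_k(p)$ lie in $\D$ and tend to $1$. Then $B$
contains a pervasive copy $(B_S)$ of $\PN$, and moreover
$B_S+B_T=B_{S\cup T}$.
\end{lem}

\begin{proof}
Replacing $p$ by $(1+p)/2$, we may assume that $|p|<1$ off the set
$P=\{x\in X:p(x)=1\}$. This set is closed, nonempty and different from
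$X$. We may also assume that $\|D_k\|=1$ and, passing to a subsequence,
that the $\lambda_k$ are distinct with $\sum(1-|\lambda_k|)<\infty$.

\smallskip
Step $1^\circ$. {\em $D_kf\to0$ for each $f\in B$.}

Let $(\phi,D)$ be a weak-star cluster point of the pairs
$(\phi_k,D_k)$. Then $D$ is a point derivation at $\phi$, with
$\|D\|\le1$, and $\phi(p)=1$. Since $n|Dp|=|D(p^n)|\le1$ for all $n$,
we have $Dp=0$. Therefore
$$|Df|=|D(fp^n)|\le\|fp^n\|\longrightarrow\|f\|_P.$$
Lemma~\ref{L:local} gives $D=0$, and the claim follows by compactness.

\smallskip
Step $2^\circ$. {\em After passing to a further subsequence, the map
$\Delta f=(D_kf)_k$ takes $B$ onto $c_0$.}

Choose $w_k\in\ker\phi_k$ with $D_kw_k=1$ and $\|w_k\|\le3$. For $n<m$,
the function $v=(p^n-p^m)w_k$ vanishes on $P$ and satisfies
$$|v|\le6|p|^n,\qquad D_kv=\lambda_k^n-\lambda_k^m.$$
For each fixed $i$,
$$|D_iv|\le3|\lambda_i^n-\lambda_i^m|
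+3|n\lambda_i^{n-1}-m\lambda_i^{m-1}|,$$
which tends to $0$ as $n\to\infty$, uniformly in $k$ and in $m>n$.

We select indices $k_1<k_2<\cdots$ and functions $v_j$ of this form,
with $k=k_j$, so that
\begin{enumerate}
\item[(i)] $|D_{k_i}v_j-\delta_{ij}|\le2^{-i-j}$ for all $i,j$;
\item[(ii)] $|v_j|\le2^{-j}$ on
$E_j=\{x\in X:\sum_{i<j}|v_i(x)|\ge1\}$.
\end{enumerate}
Suppose the choices have been made for $i<j$. The set $E_j$ is compact
and misses $P$. First fix $n$ so large that, whatever $k_j$ and $m>n$
may be, (ii) holds and $|D_{k_i}v_j|\le2^{-i-j}$ for $i<j$. Next, using
Step $1^\circ$, take $k_j$ so large that $|D_{k_j}v_i|\le2^{-i-j}$ for
$i<j$ and $|\lambda_{k_j}^n-1|\le2^{-2j-1}$. Finally take $m>n$ with
$|\lambda_{k_j}|^m\le2^{-2j-1}$. This completes the induction. We
relabel $k_j$ as $j$.

At a given point of $X$, the first partial sum of $\sum|v_j|$ to reach
$1$ is at most $7$, and by (ii) the later terms add at most $1$. So
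$\sum|v_j|\le8$ on $X$, and $Lc=\sum c_jv_j$ defines a bounded operator
$L:c_0\to B$. By (i), $\|\Delta L-I\|\le\frac12$. Hence $\Delta L$ is
invertible, and $\Delta$ is onto.

\smallskip
Step $3^\circ$. {\em The algebra $\ker\Delta$ is pervasive.}

Let $\mu\perp\ker\Delta$ be supported on a closed set $F\ne X$. Since
$\Delta$ is onto, there is $(a_k)\in\ell^1$ with
$$\int f\,d\mu=\sum_k a_kD_kf\qquad(f\in B).$$
Fix $j$, and let $b$ be the Blaschke product with zeros $\lambda_k$,
$k\ne j$. These zeros accumulate only at $1$, so $\beta(z)=(1-z)b(z)$
belongs to the disk algebra. Thus $g=\beta\circ p$ lies in $B$, and
$\phi_k(g)=\beta(\lambda_k)$ vanishes precisely when $k\ne j$. It
follows that
$$\int fg^2\,d\mu=a_j\beta(\lambda_j)^2D_jf\qquad(f\in\ker\phi_j).$$
As $D_j\ne0$, Lemma~\ref{L:local} forces $a_j=0$. So $\mu\perp B$, and
$\mu=0$.

\smallskip
Now let $B_S=\{f\in B:D_kf=0\text{ for all }k\notin S\}$. This is a
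closed algebra containing $\ker\Delta$, so it is pervasive. It is
proper, because $B$ has a nonzero point derivation and $C(X)$ has none.
It is also the preimage, under the surjection $\Delta$, of the space of
null sequences supported on $S$. Hence the $B_S$ are distinct and have
the stated sums and intersections.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(b)]
Let $u\in A$ be nonconstant and unimodular. For $0<\lambda<1$, so is
$u_\lambda=(u-\lambda)/(1-\lambda u)$. It is not invertible in $A$,
since otherwise $\overline{u_\lambda}\in A$, contrary to
Proposition~\ref{P:known}. Multiplication by $u_\lambda$ is an
isometry, so the ideals $u_\lambda A$ and $u_\lambda^2A$ are closed,
and
$$u_\lambda A/u_\lambda^2A\cong A/u_\lambda A\ne\{0\}$$
as Banach spaces.

Case $1^\circ$. Suppose $A/u_\lambda A$ is finite-dimensional for every
$\lambda\in(0,1)$. Then $A/u_\lambda^2A$ is a finite-dimensional
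commutative algebra, hence a product of local algebras with nilpotent
maximal ideals. The class of $u_\lambda$ is a nonzero nilpotent, so one
of these maximal ideals is nonzero, and therefore differs from its
square. Thus $A/u_\lambda^2A$ has a nonzero point derivation. This
lifts to a bounded point derivation on $A$, at a character $\phi$ with
$\phi(u_\lambda)=0$, that is, with $\phi(u)=\lambda$. Let $\lambda$
tend to $1$ along a sequence, and apply Lemma~\ref{L:der} with $p=u$.

Case $2^\circ$. Suppose $Z=vA/v^2A$ is infinite-dimensional for some
$v=u_\lambda$. Like every infinite-dimensional Banach space, $Z$
contains a basic sequence $(e_n)$ \cite[Theorem 1.a.5]{LT}. Let $Z_S$
be the closed span of $\{e_n:n\in S\}$. These spaces are distinct, with
$Z_S\cap Z_T=Z_{S\cap T}$ and $\textup{clos}(Z_S+Z_T)=Z_{S\cup T}$.
Let $V_S$ be the preimage of $Z_S$ in $vA$, and put $A_S=\C+V_S$. Since
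$$V_SV_S\subseteq v^2A\subseteq V_S,$$
each $A_S$ is a closed unital subalgebra of $A$. It is pervasive,
because $|v|=1$ and so $v^2A$ is dense in $C(F)$ whenever $A$ is. The
quotient map is open and $1\notin vA$, so distinctness and the lattice
relations pass from the $Z_S$ to the $A_S$.
\end{proof}

\begin{cor}\label{C:cantor}
On some Cantor set $K$, the algebra $C(K)$ contains a pervasive copy
$(R_S)$ of $\PN$ with $R_S+R_T=R_{S\cup T}$.
\end{cor}

\begin{proof}
Take $K$ and $\Omega$ as in Proposition~\ref{P:cantor}. Normalize a
nonconstant $p\in A(\Omega)$ so that $\|p\|=1=p(z_0)$ for some
$z_0\in K$. Since $\Omega$ is connected and dense in the sphere,
$|p|<1$ on $\Omega$, and there are points $z_k\in\Omega\cap\C$ with
$z_k\to z_0$ and $p'(z_k)\ne0$. Apply Lemma~\ref{L:der} to $A(\Omega)$,
with $D_kf=f'(z_k)$.
\end{proof}

\subsection{Transplanting from a Cantor Set}

Browder and Wermer \cite{BW} constructed Dirichlet algebras as
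intersections of algebras whose annihilating measures are mutually
singular. We use their idea for pervasiveness. What is needed is that
{\em any} two pervasive algebras, on spaces of the following kinds, can
be put in such a position. We write $\theta_*\nu$ for the image of a
measure $\nu$ under a map $\theta$.

\begin{thm}\label{T:transplant}
Let $A$ be pervasive on a perfect metrizable space $X$, and let $R$ be
pervasive on a Cantor set $K$. Then there is a continuous surjection
$\theta:K\to X$ such that
\begin{enumerate}
\item $C(K)=R+\{f\circ\theta:f\in A\}$;
\item $B=\{f\in A:f\circ\theta\in R\}$ is pervasive on $X$.
\end{enumerate}
\end{thm}

\begin{proof}
Recall that a Cantor set maps continuously onto each nonempty compact
metrizable space \cite[Theorem 4.18]{Ke}. Fix a metric on $X$. The
continuous surjections $K\to X$ then form a nonempty complete metric
space $\Sigma$ under the uniform distance.

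For $g\in C(X)$ and $h\in C(K)$, both of norm less than $1$, and for
$\eps>0$, let $G(g,h,\eps)$ consist of those $\theta\in\Sigma$ for
which there are $u\in g+A$ and $v\in h+R$ with
$$\|u\|<1,\qquad\|u\circ\theta-v\|<2\eps.$$
This set is open, because each $u$ is uniformly continuous. We claim
that it is dense.

Let $\theta_0\in\Sigma$ and $\delta>0$. Partition $K$ into nonempty
clopen sets $K_1,\dots,K_m$ with
$\textup{diam}\,\theta_0(K_i)<\delta$. Let $X_i$ be the closed
$\delta$-neighborhood of $\theta_0(K_i)$. The $X_i$ cover $X$, have
nonempty interior, and have diameter at most $3\delta$. Choose
$c_1,\dots,c_n\in\D$ so that the open disks of radius $\eps$ about them
cover $\D$. For $i\le m$ and $j\le n$, choose distinct peak points
$x_{ij}\in X_i$ for $A$, and distinct peak points $y_{ij}\in K_i$ for
$R$. Lemma~\ref{L:peak} provides $u\in g+A$ and $v\in h+R$, both of
norm less than $1$, with
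$$u(x_{ij})=c_j=v(y_{ij}).$$

The sets $X_{ij}=\{x\in X_i:|u(x)-c_j|\le\eps\}$ are compact and
nonempty, and their union over $j$ is $X_i$. Likewise the open sets
$\{y\in K_i:|v(y)-c_j|<\eps\}$ cover $K_i$, and the $j$-th contains
$y_{ij}$. Since $K_i$ is zero-dimensional, we may partition it into
clopen sets $K_{ij}\ni y_{ij}$ with $|v-c_j|<\eps$ on $K_{ij}$. Each
$K_{ij}$ is a Cantor set, so we may define $\theta$ on it to be a
continuous map onto $X_{ij}$. The resulting $\theta$ belongs to
$\Sigma$, lies within $3\delta$ of $\theta_0$, and satisfies
$\|u\circ\theta-v\|<2\eps$. This proves the claim.

By Baire's theorem, some $\theta$ lies in $G(g,h,1/k)$ for all
$k\in\N$ and all $g,h$ in fixed countable dense subsets of the two open
unit balls. Give $E=(C(X)/A)\oplus(C(K)/R)$ the maximum norm, and
consider the contraction
$$\Phi:C(X)\to E,\qquad\Phi u=(u+A,\ u\circ\theta+R).$$
By the choice of $\theta$, it maps the unit ball onto a dense subset of
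the unit ball of $E$. So its adjoint is an isometry:
\begin{equation}\label{E:isometry}
\|\mu+\theta_*\nu\|=\|\mu\|+\|\nu\|
\qquad(\mu\in A^\perp,\ \nu\in R^\perp).
\end{equation}
In particular $\Phi$ is onto. Solving $\Phi f=(0,h+R)$ gives
assertion 1.

Since $B=\ker\Phi$ and $\Phi$ is onto, each $\sigma\in B^\perp$ has the
form $\mu+\theta_*\nu$ with $\mu\in A^\perp$ and $\nu\in R^\perp$. We
have $|\sigma|\le|\mu|+\theta_*|\nu|$, and by (\ref{E:isometry}) the
two sides have equal total mass. Hence
$$|\sigma|=|\mu|+\theta_*|\nu|.$$
If $\mu\ne0$, then $|\mu|$ has support $X$. If $\nu\ne0$, then $|\nu|$
has support $K$, so $\theta_*|\nu|$ has support $\theta(K)=X$. Thus
every nonzero element of $B^\perp$ has support $X$, which gives
assertion 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(a)]
Take $(R_S)$ from Corollary~\ref{C:cantor}, and apply
Theorem~\ref{T:transplant} to $A$ and $R=R_\emptyset$. Put
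$$A_S=\{f\in A:f\circ\theta\in R_S\}.$$
Each $A_S$ is a closed algebra containing the pervasive algebra
$A_\emptyset$, and so is pervasive. The linear map
$f\mapsto f\circ\theta+R_\emptyset$ takes $A$ onto $C(K)/R_\emptyset$,
and $A_S$ is the preimage of $R_S/R_\emptyset$. So the $A_S$ are
distinct, $A_S\cap A_T=A_{S\cap T}$, and $A_S+A_T=A_{S\cup T}$.
Finally $R_S\ne C(K)$, so $A_S\ne A$, and $A_S$ is proper.
\end{proof}

\subsection{Consequences}

As a statement about order, Theorem~\ref{T:main}(a) cannot be improved.

\begin{cor}
Let $A$ be pervasive on a perfect metrizable space. A partially ordered
set is order-isomorphic to a family of pervasive subalgebras of $A$ if
and only if it is order-isomorphic to a family of subsets of $\N$.
\end{cor}

\begin{proof}
Sufficiency is Theorem~\ref{T:main}(a). Conversely, let $(O_n)$ be a
countable base for the norm topology of $A$. Then
$B\mapsto\{n:B\cap O_n\ne\emptyset\}$ is an order imbedding of the
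closed subsets of $A$ in $\PN$.
\end{proof}

Under either hypothesis of Theorem~\ref{T:main}, the pervasive
subalgebras of $A$ include a chain ordered like $\R$ and a family of
continuum many pairwise incomparable algebras, since $\PN$ contains
both. They also include an infinite descending chain with pervasive
intersection: take $S=\{n,n+1,\dots\}$ for $n\in\N$.

\begin{cor}
A compact metrizable space carries a proper pervasive algebra if and
only if it is perfect.
\end{cor}

\begin{proof}
Use Proposition~\ref{P:known}, and Theorem~\ref{T:main}(a) with
$A=C(X)$.
\end{proof}

Metrizability cannot simply be omitted here. A space with uncountably
many disjoint nonempty open sets has no measure of full support, and so
carries no proper pervasive algebra.

\section{An Example on the Interval}\label{arc}

The algebra constructed in this section satisfies hypothesis (a) of
Theorem~\ref{T:main}, but not the hypothesis of
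Proposition~\ref{P:chain}. It has no nonconstant unimodular element,
since such an element would be invertible.

\begin{thm}\label{T:arc}
There is a proper pervasive algebra $A$ on $[0,1]$ with $M(A)=[0,1]$.
\end{thm}

The generators $f_1,f_2,\dots$ of $A$ will be the coordinates of a
curve, which we confine to finer and finer strings of boxes in spaces
of growing dimension. One kind of refinement produces pervasiveness,
and another removes unwanted characters. Throughout, we keep
$\overline{z_1}$ at distance more than $\frac12$ from the holomorphic
functions.

\subsection{Strings of Boxes}

Distances in $\C^d$ are Euclidean, $\pi_d$ denotes projection on the
first $d$ coordinates, and $\widehat Y$ is the polynomial hull of a
compact set $Y$. A {\em box} in $\C^d=\R^{2d}$ is a product of $2d$
nonempty bounded open intervals. A {\em string} is a finite sequence
$\W=(W_1,\dots,W_m)$ of boxes with $W_i\cap W_{i+1}\ne\emptyset$ for
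$i<m$. Repetitions are allowed, and nonconsecutive boxes may overlap.
We put $|\W|=\bigcup_i\textup{clos}\,W_i$.

A {\em holomorphic function on $\W$} is a tuple $h=(h_1,\dots,h_m)$,
where $h_i$ is holomorphic on $W_i$ and $h_i=h_{i+1}$ on
$W_i\cap W_{i+1}$. Nothing is required on the other overlaps. For any
tuple of functions $h_i$ on the $W_i$, set
$$e(h)=\max_i\ \sup_{z\in W_i}|h_i(z)-\overline{z_1}|,$$
and define
$$\rho(\W)=\inf\{e(h):h\text{ is a holomorphic function on }\W\}.$$

Let $W$ be a box and $a,b\in W$. A {\em cutting} of $(W,a,b)$ is a
string $(V_1,\dots,V_n)$ with union $W$, with $a\in V_1$ and
$b\in V_n$, such that every holomorphic function on the string consists
of the restrictions of a single holomorphic function on $W$.

\begin{lem}\label{L:cut}
Each $(W,a,b)$ has cuttings into boxes of arbitrarily small diameter.
\end{lem}

\begin{proof}
Replace a longest side of $W$ by its first two thirds, and by its last
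two thirds. This gives two overlapping boxes with union $W$. Name them
$W'$ and $W''$, with $a\in W'$. If $b\in W''$, then $(W',W'')$ is a
cutting. Otherwise $(W',W'',W')$ is a cutting, since for a holomorphic
function on it we have $h_1=h_2=h_3$ on $W'\cap W''$, and hence
$h_1=h_3$ on $W'$.

Cuttings may be composed. Let $(V_1,\dots,V_n)$ be a cutting of
$(W,a,b)$. Put $a_0=a$ and $a_n=b$, choose $a_i\in V_i\cap V_{i+1}$ for
$0<i<n$, and replace each $V_i$ by a cutting of $(V_i,a_{i-1},a_i)$.
The result is a string. A holomorphic function on it yields holomorphic
functions $h_i$ on the $V_i$, with $h_i=h_{i+1}$ near $a_i$, and hence
throughout the convex set $V_i\cap V_{i+1}$. So the new string is again
a cutting of $(W,a,b)$.

Applying the first construction repeatedly to all the boxes makes their
diameters as small as we please.
\end{proof}

A {\em timed string} is a string $(W_1,\dots,W_m)$ together with a
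partition $0=t_0<\dots<t_m=1$. We attach the interval
$I_i=[t_{i-1},t_i]$ to $W_i$. A continuous map $\gamma:[0,1]\to\C^d$
{\em follows} $\W$ if $\gamma(I_i)\subseteq\textup{clos}\,W_i$ for all
$i$. Since boxes are convex and consecutive boxes meet, every timed
string is followed by some piecewise linear map.

A timed string $\V$ in $\C^{d'}$, where $d'\ge d$, {\em refines} $\W$
if for each box $V$ of $\V$, with interval $J$, there is an $i$ such
that $J\subseteq I_i$ and $\pi_d(V)\subseteq W_i$. Refinement is
transitive. If $\gamma$ follows a refinement of $\W$, then
$\pi_d\circ\gamma$ follows $\W$.

\subsection{Two Refinements}

The first refinement rests on Liouville's theorem.

\begin{lem}\label{L:approx}
Let $\W$ be a timed string in $\C^d$ with $\rho(\W)>\frac12$. Let
$g\in C([0,1])$, let $U\subseteq[0,1]$ be nonempty and open, and let
$\eps>0$. Then $\W$ has a refinement $\V$ in $\C^{d+1}$, with
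$\rho(\V)>\frac12$, such that the last coordinate of any map following
$\V$ is within $\eps$ of $g$ on $[0,1]\setminus U$.
\end{lem}

\begin{proof}
Subdividing an interval and repeating its box does not change $\rho$.
So we may assume that each $g(I_i)$ lies in a box $Q_i\subset\C$ of
diameter less than $\eps$, and that $I_l\subseteq U$ for some $l$.
Consecutive $Q_i$ meet, since $g(t_i)\in Q_i\cap Q_{i+1}$.

For each integer $r$ so large that $Q_l\subseteq(-r,r)^2$, let $\V_r$
have the same intervals as $\W$, and the boxes
$$W_i\times Q_i\quad(i\ne l),\qquad W_l\times(-r,r)^2\quad(i=l).$$
This refines $\W$. It has the required approximation property, because
each point outside $U$ lies in some $I_i$ with $i\ne l$.

Suppose that $\rho(\V_r)\le\frac12$ for all such $r$. Choose
holomorphic functions $h^r$ on $\V_r$ with $e(h^r)\le\frac12+\frac1r$.
They are uniformly bounded. By Montel's theorem, a subsequence
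converges locally uniformly to holomorphic functions $h_i(z,w)$ on
$W_i\times Q_i$ for $i\ne l$, and $h_l(z,w)$ on $W_l\times\C$.
Consecutive limits agree where both are defined, and
$|h_i-\overline{z_1}|\le\frac12$ for all $i$.

By Liouville's theorem, $\partial h_l/\partial w=0$. The identity
theorem carries this from each box to its neighbors, so no $h_i$
depends on $w$. The $h_i$ therefore define a holomorphic function $h$
on $\W$ with $e(h)\le\frac12$, a contradiction. So some $\V_r$ will do.
\end{proof}

For the second refinement we lift the boxes to separate graphs, with
consecutive graphs touching to high order at one point. Bounded
holomorphic functions can then hardly tell these graphs apart. A
related effect of high-order branching lies behind Cole's
counterexample to the corona theorem for Riemann surfaces
\cite[Chapter 4]{Ga2}.

\begin{lem}\label{L:hull}
Let $\W$ be a timed string in $\C^d$ with $\rho(\W)>\frac12$, and let
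$\eps>0$. Then $\W$ has a refinement $\V$, with $\rho(\V)>\frac12$ and
with boxes of diameter less than $\eps$, such that
$$\textup{dist}(\pi_d(\zeta),|\W|)<\eps
\quad\text{for all }\zeta\in\widehat{|\V|}.$$
\end{lem}

\begin{proof}
Let $\W=(W_1,\dots,W_m)$. Repeating a box if necessary, we may assume
that $m\ge2$. Choose $c_0\in W_1$, $c_m\in W_m$, and
$c_i\in W_i\cap W_{i+1}$ for $0<i<m$.

\smallskip
Step $1^\circ$. {\em The order of contact.}

Let $\rho_N$ be the infimum of $e(h)$ over all tuples of holomorphic
functions $h_i$ on $W_i$ that satisfy merely
\begin{equation}\label{E:contact}
h_i(z)-h_{i+1}(z)=O(|z-c_i|^N)\quad\text{as }z\to c_i
\qquad(0<i<m).
\end{equation}
We claim that $\rho_N>\frac12$ for some $N\in\N$. If not, there are
tuples $h^N$ satisfying (\ref{E:contact}) with
$e(h^N)\le\frac12+\frac1N$. A subsequence converges locally uniformly,
with all derivatives, to a tuple $h$ with $e(h)\le\frac12$. The Taylor
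series of $h_i-h_{i+1}$ at $c_i$ is zero, so $h_i=h_{i+1}$ on the
convex open set $W_i\cap W_{i+1}$. This contradicts
$\rho(\W)>\frac12$. Fix $N$ with $\rho_N>\frac12$.

\smallskip
Step $2^\circ$. {\em The graphs.}

For $0<i<m$ define $E_i:\C^d\to\C^d$ by
$$E_i(z)=\big((z_1-c_{i,1})^N,\dots,(z_d-c_{i,d})^N\big).$$
It vanishes only at $c_i$. For $1\le i\le m$ define
$P_i:\C^d\to(\C^d)^{m-1}$ by
$$P_i=(E_1,\dots,E_{i-1},0,\dots,0).$$
Then $P_{i+1}(z)-P_i(z)=O(|z-c_i|^N)$ as $z\to c_i$. If $z$ is none of
the $c_i$, then $P_1(z),\dots,P_m(z)$ are distinct. Put
$$Y=\bigcup_{i=1}^m\{(z,P_i(z)):z\in\textup{clos}\,W_i\}
\subset\C^{md}.$$

We claim that $\pi_d(\widehat Y)\subseteq|\W|$. Let $\zeta=(a,b)$, with
$a\in\C^d\setminus|\W|$. The values $P_k(a)$ are distinct, so there is
an $i$ such that $b\ne P_k(a)$ for all $k\ne i$. For each $k\ne i$ pick
a coordinate of the polynomial map $(z,w)\mapsto w-P_k(z)$ that is
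nonzero at $\zeta$. A multiple of their product is a polynomial $q$
with $q(\zeta)=1$ that vanishes on the graph of each $P_k$, $k\ne i$.
The compact convex set $\textup{clos}\,W_i$ is polynomially convex, so
some polynomial $s$ on $\C^d$ has $s(a)=1$ and $|s|<1$ on
$\textup{clos}\,W_i$. The polynomials $q(z,w)s(z)^n$ equal $1$ at
$\zeta$ and tend to $0$ uniformly on $Y$. So $\zeta\notin\widehat Y$,
as claimed.

Let $Y_\eta$ be the closed $\eta$-neighborhood of $Y$. The compact sets
$\widehat{Y_\eta}$ decrease to $\widehat Y$ as $\eta\downarrow0$. We may
therefore fix $\eta\in(0,\eps)$ such that
\begin{equation}\label{E:hull}
\textup{dist}(\pi_d(\zeta),|\W|)<\eps
\quad\text{for all }\zeta\in\widehat{Y_\eta}.
\end{equation}

\smallskip
Step $3^\circ$. {\em The new string.}

For each $i$, use Lemma~\ref{L:cut} and the uniform continuity of $P_i$
on $W_i$ to obtain a cutting of $(W_i,c_{i-1},c_i)$ with this property:
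for each of its boxes $V$ there is a box $Q\supseteq P_i(V)$ such that
$V\times Q$ has diameter less than $\eta$. The boxes $V\times Q$, in
the order of the cutting, form the $i$-th {\em block}. Divide $I_i$
into consecutive intervals, one for each box of the block. Let $\V$
consist of the $m$ blocks in succession.

If $V\times Q$ and $V'\times Q'$ are consecutive in the $i$-th block,
both contain $(z,P_i(z))$ for every $z\in V\cap V'$. The last box of
block $i$ and the first of block $i+1$ both contain
$$\zeta_i=(c_i,P_i(c_i))=(c_i,P_{i+1}(c_i)).$$
So $\V$ is a timed string, and it refines $\W$. Each of its boxes meets
$Y$, so $|\V|\subseteq Y_\eta$, and (\ref{E:hull}) gives the assertion
about the hull.

It remains to estimate $\rho(\V)$. Let $H$ be a holomorphic function on
$\V$. Composing its components in block $i$ with $z\mapsto(z,P_i(z))$
gives a holomorphic function on the cutting of $W_i$. This comes from a
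single holomorphic function $h_i$ on $W_i$, and
$|h_i-\overline{z_1}|\le e(H)$ there. Near $\zeta_i$, the last
component of $H$ in block $i$ and the first in block $i+1$ are the same
holomorphic function $G$. Hence, as $z\to c_i$,
$$h_i(z)-h_{i+1}(z)=G(z,P_i(z))-G(z,P_{i+1}(z))=O(|z-c_i|^N).$$
So $h$ satisfies (\ref{E:contact}), and $e(H)\ge e(h)\ge\rho_N$. Thus
$\rho(\V)\ge\rho_N>\frac12$.
\end{proof}

\subsection{The Algebra}

\begin{proof}[Proof of Theorem~\ref{T:arc}]
Take a countable dense subset of $C([0,1])$ and a countable base of
nonempty open sets for $[0,1]$. List the pairs formed from these as
$(g_n,U_n)$, $n\in\N$, with each pair occurring infinitely often.

Let $d_0=1$, and let $\W_0$ consist of the single box
$(-1,1)^2\subset\C$, with interval $[0,1]$. If $h$ is holomorphic on
this box and $0<r<1$, then
$$2\pi r^2=\Big|\int_{|z|=r}(h(z)-\bar z)\,dz\Big|\le2\pi r\,e(h).$$
So $\rho(\W_0)\ge1$.

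Given $\W_{n-1}$ in $\C^{d_{n-1}}$, apply Lemma~\ref{L:approx} with
$g_n$, $U_n$ and $\eps=1/n$. Then apply Lemma~\ref{L:hull} to the
result, again with $\eps=1/n$. We obtain a refinement $\W_n$ of
$\W_{n-1}$ in some $\C^{d_n}$, with $d_n>d_{n-1}$, such that:
\begin{enumerate}
\item[(i)] $\rho(\W_n)>\frac12$, and the boxes of $\W_n$ have diameter
less than $1/n$;
\item[(ii)] each map following $\W_n$ has a coordinate within $1/n$ of
$g_n$ on $[0,1]\setminus U_n$;
\item[(iii)] $\pi_{d_{n-1}}$ maps $\widehat{|\W_n|}$ into the
$1/n$-neighborhood of $|\W_{n-1}|$.
\end{enumerate}

Choose a map $\gamma^n$ following $\W_n$. For $k,l\ge n\ge1$, both
$\pi_{d_n}\circ\gamma^k$ and $\pi_{d_n}\circ\gamma^l$ follow $\W_n$, so
they differ by at most $1/n$. Hence, for each $j$, the $j$-th
coordinate of $\gamma^k$ converges uniformly to some
$f_j\in C([0,1])$, and
$$\Gamma_n=(f_1,\dots,f_{d_n})$$
follows $\W_n$. The closure of every box of $\W_n$ meets
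$\Gamma_n([0,1])$, so
\begin{equation}\label{E:near}
\textup{dist}\big(z,\Gamma_n([0,1])\big)\le1/n
\quad\text{for all }z\in|\W_n|.
\end{equation}
Let $A$ be the closed unital subalgebra of $C([0,1])$ generated by the
$f_j$.

\smallskip
{\em $A$ is pervasive.} A closed set $F\ne[0,1]$ misses some basic open
set $U$. For each $g$ in our dense set, the pair $(g,U)$ occurs
infinitely often, so by (ii) $g|F$ is a uniform limit of elements of
$A|F$. Thus $A|F$ is dense in $C(F)$. In particular $A$ separates
points.

\smallskip
{\em $A$ is proper.} If $\overline{f_1}\in A$, there are $d$ and a
polynomial $q$ with $|q(f_1,\dots,f_d)-\overline{f_1}|<\frac14$ on
$[0,1]$. Then $|q(z)-\overline{z_1}|<\frac12$ on a neighborhood of the
compact set $(f_1,\dots,f_d)([0,1])$. By (\ref{E:near}), that
neighborhood contains $\pi_d(|\W_n|)$ for large $n$. Restricting
$q\circ\pi_d$ to the boxes of $\W_n$ gives $\rho(\W_n)\le\frac12$,
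contrary to (i).

\smallskip
{\em $M(A)=[0,1]$.} Let $\phi\in M(A)$, and put
$\xi_n=(\phi(f_1),\dots,\phi(f_{d_n}))$. For each polynomial $q$ we have
$|q(\xi_n)|=|\phi(q\circ\Gamma_n)|\le\|q\|_{|\W_n|}$, so
$\xi_n\in\widehat{|\W_n|}$. Since $\xi_n=\pi_{d_n}(\xi_{n+1})$, property
(iii) and (\ref{E:near}) provide $s_n\in[0,1]$ with
$$|\xi_n-\Gamma_n(s_n)|\le2/n.$$
So $f_j(s_n)\to\phi(f_j)$ for each $j$. If $s$ is a cluster point of
$(s_n)$, then $\phi(f_j)=f_j(s)$ for all $j$. Hence $\phi$ is
evaluation at $s$.
\end{proof}

\section{Final Questions}

1. Suppose $A$ is proper and pervasive on a nonmetrizable space $X$,
and $M(A)=X$. Must $A$ contain a smaller pervasive algebra? By
Proposition~\ref{P:chain} and Theorem~\ref{T:main}, only algebras of
this kind could be minimal among the proper pervasive algebras.

2. For nonmetrizable $X$, does $M(A)\ne X$ already imply that a
pervasive $A$ contains a pervasive copy of $\PN$?

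3. Our algebra on the interval is built from infinitely many
generators. Is there a finitely generated example? Is there a maximal
one?

4. Which metrizable continua $X$ carry a proper pervasive algebra with
$M(A)=X$?

\end{document}
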